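\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amscd}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notat*}{Notation}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}^M}
\newcommand{\an}{\mathrm{an}}
\newcommand{\spl}{\mathrm{sp}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Spec}{\mathrm{Spec}\,}
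\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cl}{\mathrm{cl}}

\title{Algebraization for zero-cycles in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a regular projective flat scheme over $\mathbb F_q[[\pi]]$. We show that a one-cycle on $X$ is divisible by $p^r$ as soon as its restrictions to all thickenings of the special fiber are. If $X$ is smooth, we deduce that the cycle class map to logarithmic de Rham--Witt cohomology is bijective, and that the Chow group of zero-cycles of the generic fiber is profinite modulo $p^r$. The proof inverts the restriction map by a residue calculus on Berkovich spaces. The construction works over every regular henselian local ring and with arbitrary finite coefficients.
\end{abstract}
\maketitle

\section{Introduction}
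Let $A$ be a complete discrete valuation ring with uniformiser $\pi$, fraction field $K$ and perfect residue field $k$ of characteristic $p>0$. Let $X$ be regular, projective and flat over $A$, of pure relative dimension $d\geq 1$. Put $X_n=X\otimes_A A/(\pi^n)$ and write $i:X_1\to X$ for the inclusion. Whenever Bloch's formula is available, a one-cycle on $X$ can be restricted to the thickenings of the special fiber:
$$\res:\CH^d(X)/m\longrightarrow H^d(X_1,i^*\K_d/m)\longrightarrow H^d(X_1,\K_{d,X_n}/m).$$

For $m$ prime to $p$ and good or semistable reduction, no information is lost, even for $n=1$. This is due to Saito and Sato \cite{SS10} for finite or separably closed $k$, and to Bloch \cite[App.]{EW} and Kerz, Esnault and Wittenberg \cite{KEW} by geometric methods. For $m=p^r$ the thickenings are needed. When $X$ is smooth and $K$ has characteristic zero, it is conjectured in \cite[Sec.~10]{KEW} that they suffice. L\"uders \cite{Lu17} proved that, for smooth $X$ and in any characteristic, the map to each thickening is surjective. He related it to the $p$-adic cycle class map, whose surjectivity over $p$-adic fields had been shown in \cite{SS14}. The remaining problem is injectivity; see \cite[Sec.~3.5]{Lu26} for a recent account of the parallel problem in weight $d+1$.

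In this article we are mainly concerned with the case where $K$ has characteristic $p$ as well. Here there is an additional difficulty. Units close to $1$ are no longer $p$-th powers, so rigidity fails and no single thickening is enough: $\Pic(X)/p$ is already infinite for a smooth curve of positive genus. One therefore has to exclude nonzero cycle classes which are arbitrarily small. Krishna and Majumder \cite{KM} recently determined the right kernel and the left cokernel of the Brauer--Manin pairing over such fields, but their results do not bound the Chow group from above.

Consider the commutative diagram
\begin{equation}\label{square}
\begin{CD}
\CH^d(X)/p^r @>{\res}>> H^d(X_1,i^*\K_d/p^r)\\
@V{\varrho}VV @VVV\\
H^d_{\et}(X,W_r\Omega^d_{X,\log}) @>{\cong}>> H^d_{\et}(X_1,i^*W_r\Omega^d_{X,\log}),
\end{CD}
\end{equation}
where $\varrho$ is the cycle class map. Our main result is the following.

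\begin{theorem}\label{main}
Let $k$ be finite, $A=k[[\pi]]$ and $r\geq 1$.
\begin{enumerate}
\item The map $\CH^d(X)/p^r\to\varprojlim_n H^d(X_1,\K_{d,X_n}/p^r)$ is injective.
\item If $X$ is smooth over $A$, then all maps in \eqref{square} are isomorphisms.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{profinite}
In the situation of Theorem \ref{main}(2), the group $\CH_0(X_K)/p^r$ is the quotient of the profinite group $H^d_{\et}(X,W_r\Omega^d_{X,\log})$ by a finite subgroup. In particular it is profinite.
\end{corollary}

Theorem \ref{main} rests on the construction of a map in the opposite direction. This construction does not depend on the characteristic, on the coefficients or on the dimension of the base. Write $h_0(X/S)$ for the group of relative zero-cycles modulo $\A^1$-homotopy (Definition \ref{defF}).

\begin{theorem}\label{trace}
Let $S$ be the spectrum of a regular henselian local ring and $m\geq1$. Let $X\to S$ be proper and flat, with Cohen--Macaulay fibers of pure dimension $d\geq1$ and closed fiber $i:X_1\to X$. There is a homomorphism
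$$\tr:H^d(X_1,i^*\K_d/m)\longrightarrow h_0(X/S)/m$$
which sends the Koszul class of a complete intersection $Z\subset X$, finite and flat over $S$, to $[Z]$. It commutes with base change along local homomorphisms of such rings which induce the identity on the residue field.
\end{theorem}

In mixed characteristic Theorem \ref{trace} also gives the conjecture of \cite{KEW} for complete $A$ (Corollary \ref{mixed}).

The idea of the proof is as follows. A class in $H^d(X_1,i^*\K_d/m)$ is a sum of products $\chi\cdot\{u_1,\dots,u_d\}$ of a combinatorial class with compact support and a symbol. If the symbol is in general position, we push $\chi$ forward along $u$ to $\Gm^d$, with coefficients in relative zero-cycles on $X$. We then integrate out one coordinate at a time. Each integration takes place on a relative curve. There the obstruction to obtaining a cycle is a Brauer class, which vanishes by Artin's theorem. Berkovich spaces are used because, unlike the Nisnevich topology, they satisfy proper base change.

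Several ingredients are borrowed. The strategy of inverting the restriction map is Bloch's. The treatment of relative curves follows Suslin and Voevodsky \cite{SV} and Artin \cite[Sec.~3]{Gr}. The cubical relations among symbols are in the style of Totaro \cite{To}, and the Steinberg relation is obtained by Tate's norm argument \cite{Ta}. The trace itself is modelled on Kato's residue maps for higher local fields and on Voevodsky's cancellation theorem.

\begin{notat*}
Cohomology of schemes is Nisnevich cohomology unless indicated otherwise. We write $\K_d$ for the sheafification of $R\mapsto (R^\times)^{\otimes d}/\langle a_i+a_j=1,\ i\neq j\rangle$. It surjects onto the improved sheaf $\hat{\mathcal K}^M_d$, with kernel supported at points with finite residue field \cite{Ke10}. So the two sheaves have the same $H^d$ on $X_1$, and we do not distinguish these groups. In Sections \ref{secB}--\ref{secS}, $S=\Spec A$ and $X$ are as in Theorem \ref{trace}, $k$ is the residue field and $\Lambda=\Z/m$.
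\end{notat*}

\section{Berkovich spaces}\label{secB}
Give $k$ the trivial absolute value. For a separated $S$-scheme $Y$ of finite type, let $Y^\an$ be the topological space underlying the Berkovich analytification of the \emph{closed fiber} $Y_k$. A point $\xi\in Y^\an$ has a completed residue field $\H(\xi)$. We use the following facts (\cite[Sec.~3.4, 3.5]{Be90}, \cite[Thm.~3.4.1]{Be93}).
\begin{enumerate}
\item $Y^\an$ is locally compact and Hausdorff. It is compact if $Y_k$ is proper, and $H^q_c(Y^\an,-)=0$ for $q>\dim Y_k$. The same holds for analytifications over any complete field. The fiber of $Y'^\an\to Y^\an$ over $\xi$ is the analytification of $Y'\times_Y\Spec\H(\xi)$.
\item Let $U\to Y$ be separated and \'etale. The set $U^\spl\subset U^\an$ of points which have the same completed residue field as their image is open, and $U^\spl\to Y^\an$ is a local homeomorphism.
\end{enumerate}
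The functor $U\mapsto U^\spl$ preserves fiber products and turns Nisnevich coverings into coverings. So it defines a morphism from $Y^\an$ to the Nisnevich topos of $Y_k$.

For a presheaf $\G$ on affine \'etale $Y$-schemes, we write $\G^\an$ for the inverse image of $i^*\G$. Its stalk at $\xi$ is $\G(\O_\xi)$. Here $\O_\xi$ is the colimit of the rings $\O(U)$ over all $U$ with a point of $U^\spl$ above $\xi$. This is a henselian local ring. Its residue field $\kappa(\xi)$ is dense in $\H(\xi)$ and separably closed in it.

\begin{lemma}\label{coend}
Let $\G$ be a presheaf of $\Lambda$-modules and $n\geq\dim Y_k$. Then $H^n_c(Y^\an,\G^\an)$ is generated by elements $\chi\otimes a$, with $\chi\in H^n_c(U^\spl,\Lambda)$ and $a\in\G(U)$. The only relations are bilinearity and $f_!\chi\otimes a=\chi\otimes f^*a$ for $f:U'\to U$. The analogous statement holds on a closed subspace of cohomological dimension at most $n$.
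\end{lemma}
\begin{proof}
Both groups are right exact in $\G$ and commute with direct sums. They agree on the presheaf freely generated by $U$.
\end{proof}

\begin{definition}\label{defF}
Let $B$ be a regular $S$-scheme and $Y$ a separated $B$-scheme of finite type. Let $c(Y/B)$ be the free abelian group on the integral closed subschemes of $Y$ which are finite and surjective over a component of $B$. Let $h_0(Y/B)$ be its quotient by the differences of the restrictions to $0$ and $1$ of elements of $c(Y\times\A^1/B\times\A^1)$. We put
$$\F(B)=h_0(X\times_SB/B)/m.$$
\end{definition}

Relative cycles pull back along all morphisms of regular schemes, and they compose as finite correspondences \cite[Sec.~9.1]{CD}. Thus for $U$ smooth over $B$ there is a pairing
$$\F(U)\times h_0(U/B)/m\to\F(B),\qquad (a,D)\mapsto a(D).$$
It is compatible with base change, and $(f^*a)(D)=a(f_*D)$. A finite flat $B$-scheme $Z$ with an $S$-morphism to $X$ defines an element $[Z]\in\F(B)$, whose formation commutes with base change.

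\section{Relative curves}\label{secC}
In this section all cohomology of schemes is \'etale, and $B$ is a regular affine scheme.

By a \emph{curve over $B$} we mean a separated \'etale morphism $f:U\to\PP^1_B$ of finite type such that no fiber of $U\to B$ contains a complete curve. Let $\bar U$ be the normalisation of $\PP^1_B$ in $U$. Let $j:U\to\bar U$ be the inclusion and $\partial$ the reduced complement. Put
$$H(U)=H^1(\PP^1_B,f_!\Gm)=H^1(\bar U,j_!\Gm),\qquad E(U)=H^1(\PP^1_B,f_!\Gm\otimes^L\Lambda).$$
Then $H(U)/m$ is a subgroup of $E(U)$. There are natural maps
$$c(U/B)\xrightarrow{\ \cl\ }H(U)\longrightarrow\Pic(\bar U,\partial),$$
where the last group classifies line bundles with a trivialisation on $\partial$. We write $\gamma\equiv\gamma'$ if two elements of $H(U)$ have the same image in it.

\begin{definition}
A cycle $D\in c(U/B)$ \emph{represents} $\gamma\in E(U)$ if $\gamma$ is the image of some $\gamma_0\in H(U)$ with $\gamma_0\equiv\cl(D)$.
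\end{definition}

This relation is preserved by base change between regular schemes. It is also preserved by push-forward along a morphism of curves $U'\to U$. Indeed, the push-forward is induced by the norm for the finite map $\bar U'\to\bar U$, and the norm of a unit equal to $1$ on $\partial'$ is equal to $1$ on $\partial$.

For the rest of the section $B$ is henselian local, with residue field $\kappa$.

\begin{lemma}\label{contract}
There are an open subscheme $U'\subset U$ containing $U_\kappa$ and a projective $B$-scheme $C\supset U'$, with fibers of dimension at most one, such that $\partial_C=C\setminus U'$ is finite over $B$. Moreover, $H^1(C,j_!\Gm)\to H(U)$ is surjective and $H^1(C,j_!\Gm\otimes^L\Lambda)\to E(U)$ is bijective.
\end{lemma}
\begin{proof}
Since $B$ is henselian, there is an effective divisor $D_0\subset U$, finite over $B$, which meets every component of $U_\kappa$. The transition maps between the finite modules $H^1(\bar U,\O(nD_0))$ are surjective, hence bijective for large $n$. For such $n$, every section of $\O(nD_0)$ over $D_0$ lifts to $\bar U$. So $\O(nD_0)$ is globally generated.

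Stein factorisation gives a map $c:\bar U\to C$ with $c_*\O=\O$. It contracts exactly those curves in fibers which miss $D_0$. The closed set $\partial_C=c(\partial)$ has finite closed fiber, so it is finite over $B$. Every contracted curve meets $\partial$. Hence $c$ is an isomorphism over $U'=C\setminus\partial_C$. A point of $U_\kappa$ is isolated in its fiber under $c$, and this fiber is connected. Therefore $U_\kappa\subset U'$.

The assertion on $E(U)$ is proper base change. For a proper morphism and an arbitrary abelian sheaf, the base change map is bijective in degree $0$ and injective in degree $1$ \cite[XII, 5.1]{SGA4}. Applied to $c$, this gives $H^1(C,j_!\Gm)=H(U')$. Applied to $\PP^1_B\to B$, it shows that a sheaf vanishing on the closed fiber has no $H^1$. So $H(U')\to H(U)$ is onto.
\end{proof}

\begin{lemma}\label{unique}
Every element of $H(U)/m$ is represented by a cycle, and the class of this cycle in $h_0(U/B)/m$ is unique.
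\end{lemma}
\begin{proof}
An element $\gamma_0\in H(U)$ comes from a line bundle on $C$ trivialised along $\partial_C$. As $\partial_C$ is semilocal, the trivialisation extends to a generator on a Zariski neighbourhood. The divisor $D$ of this rational section is proper over $B$ and contained in $U$. So $D\in c(U/B)$, and $\gamma_0\equiv\cl(D)$.

Suppose that $D$ and $D'$ represent the same class. By what we have just shown, $\cl(D-D'-mD_1)\equiv0$ for some cycle $D_1$. Thus $D-D'-mD_1$ is the divisor of a rational function $g$ on $\bar U$ which is regular near $\partial$ and equal to $1$ on $\partial$. The divisor of $s+(1-s)g$ on $\bar U\times\A^1$ misses $\partial\times\A^1$. It is therefore a homotopy from $\mathrm{div}(g)$ to $0$.
\end{proof}

Now assume that $\kappa$ is dense and separably closed in a complete non-archimedean field $\H$. Let $\chi\in H^1_c(U_\H^\an,\Lambda)$ be a class in \emph{topological} cohomology. It defines a finite \'etale torsor on $\bar U_\H^\an$, trivialised along the boundary, and this torsor is algebraic by GAGA. The fields $\kappa$ and $\H$ have the same absolute Galois group. By proper base change we get
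$$\chi^{\et}\in H^1(\PP^1_\H,f_!\Lambda)\cong H^1(\PP^1_\kappa,f_!\Lambda)\cong H^1(\PP^1_B,f_!\Lambda).$$
A unit $u$ on $U$ is a map $\Z\to\Gm$. It sends $\chi^{\et}$ to a class $\chi\cup u\in E(U)$.

\begin{proposition}\label{artin}
The class $\chi\cup u$ lies in $H(U)/m$.
\end{proposition}
\begin{proof}
By Lemma \ref{contract} it suffices to show that its boundary $\alpha\in H^2(C,j_!\Gm)$ vanishes. The group $H^1(\partial_C,\Gm|_{\partial_C})$ is a sum of Picard groups of henselian local rings, hence zero. So it is enough to consider the image of $\alpha$ in $H^2(C,\Gm)$. This is a torsion class. By Gabber's theorem \cite{dJ} it is the class of an Azumaya algebra $\mathcal A$.

As $H^2_c(U_\H^\an,\Z)=0$, the class $\chi$ lifts to integral coefficients. Hence $\alpha$ vanishes on the analytic space $C_\H^\an$. By GAGA, $\mathcal A$ splits over $C_\H$.

The stack of splittings of $\mathcal A$ on $C_\kappa$ is smooth over $\kappa$, because coherent $H^2$ vanishes on a curve. Its $\H$-point lifts to a smooth $\kappa$-scheme mapping to the stack \cite[Thm.~6.3]{LMB}. A smooth $\kappa$-scheme with an $\H$-point has a $\kappa$-point: use \'etale coordinates, the implicit function theorem and the assumptions on $\kappa\subset\H$. So $\mathcal A$ splits on $C_\kappa$.

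Finally we apply Artin's argument. By a limit argument we may replace $B$ by the henselisation of a finitely generated $\Z$-algebra. The splitting lifts to all infinitesimal neighbourhoods of $C_\kappa$, again because coherent $H^2$ vanishes. Grothendieck's existence theorem and Artin approximation give a splitting over $C$.
\end{proof}

\section{Residues on the cube}\label{secR}
Let $Y$ be smooth and separated over $S$, and let $q:(Y\times\Gm)^\an\to Y^\an$ be the projection. Let $u$ be the coordinate on $\Gm$.

For $\epsilon\in\{0,\infty\}$ consider the sheaf $\F^\an$ on $(Y\times(\Gm\cup\{\epsilon\}))^\an$. Its restriction to the face $u=\epsilon$ carries a boundary map $\delta_\epsilon$ to $R^1q_!\F^\an$. It also carries a pull-back map $r_\epsilon$ to the sheaf $\F^\an$ of $Y$.

\begin{proposition}\label{rho}
There is a morphism of sheaves $\rho:R^1q_!\F^\an\to\F^\an$ with $\rho\delta_0=\eta\, r_0$ and $\rho\delta_\infty=-\eta\, r_\infty$ for a universal sign $\eta$. It commutes with restriction to smooth closed subschemes of $Y$, and with the base changes of $S$ in Theorem \ref{trace}.
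\end{proposition}
\begin{proof}
Fix $\xi\in Y^\an$. The ring $\O_\xi$ is regular; put $B=\Spec\O_\xi$. By topological base change and Lemma \ref{coend}, the stalk of $R^1q_!\F^\an$ is generated by elements $\chi\otimes a$. Here $U\to Y\times\Gm$ is affine and \'etale, $a\in\F(U)$, and $\chi$ is a compactly supported class on the fiber of $U^\spl$ over $\xi$. Extend $\chi$ by zero to $U^\an_{\H(\xi)}$. By Proposition \ref{artin} and Lemma \ref{unique}, a cycle $D\in c(U_B/B)$ represents $\chi\cup u$. We put
$$\rho(\chi\otimes a)=a(D)\in\F(\O_\xi).$$
This is independent of $D$ and bilinear. It respects the relations of Lemma \ref{coend}, because representing cycles push forward. The compatibilities hold because representing cycles pull back.

We check that these maps on stalks form a morphism of sheaves. Let $\chi$ vary in a section near $\xi$. The class $\chi^{\et}$, the cycle $D$ and the fact that $D$ represents $\chi^{\et}\cup u$ all descend to an \'etale $Y$-scheme $V$ with a point of $V^\spl$ above $\xi$. Both $\chi$ and $\chi^{\et}$ define sections of the first direct image with compact support in analytic \'etale cohomology. They agree at $\xi$, hence near $\xi$ \cite[Thm.~5.3.1]{Be93}. So at all nearby points $\rho(\chi\otimes a)$ is the germ of $a(D)\in\F(V)$.

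It remains to compute $\rho\delta_\epsilon$. A germ along the face is an element $a\in\F(U)$, where $U$ is an affine curve over $B$ on which $u=\epsilon$ cuts out a single section $s$. We have $\delta_\epsilon a=\chi_s\otimes a$, where $\chi_s$ is the boundary of $1\in H^0(s,\Z)$. The function $u$ gives a morphism of exact sequences on $U$:
$$\begin{CD}
0@>>>\Z_{U\setminus s}@>>>\Z@>>>\Z_s@>>>0\\
@. @VVV @VV{1\mapsto u}V @VV{\mathrm{ord}_s(u)}V\\
0@>>>\Gm@>>>j_*\mathbb G_{m,U\setminus s}@>>>\Z_s@>>>0.
\end{CD}$$
So the image of $\chi_s\cup u$ in $E(U)$ is $\eta\,\mathrm{ord}_s(u)\,\cl(s)$. Lemma \ref{unique}, applied to $U$, gives $\rho(\chi_s\otimes a)=\eta\,\mathrm{ord}_s(u)\,a(s)$.
\end{proof}

In top degree the Leray spectral sequence gives
$$H^n_c((\Gm^n)^\an,\F^\an)=H^{n-1}_c((\Gm^{n-1})^\an,R^1q_!\F^\an).$$
Integrating out the coordinates from last to first, we obtain
$$\rho_n:H^n_c((\Gm^n)^\an,\F^\an)\longrightarrow\F(S).$$
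Let $\delta_{l,\epsilon}$ and $r_{l,\epsilon}$ denote the boundary map and the pull-back for the face $u_l=\epsilon$.

\begin{corollary}\label{faces}
We have $\rho_n\delta_{l,\epsilon}=\pm\rho_{n-1}r_{l,\epsilon}$. The sign depends only on $(n,l,\epsilon)$, and it is opposite for $\epsilon=0$ and $\epsilon=\infty$.
\end{corollary}
\begin{proof}
Integration of the coordinates with index greater than $l$ commutes with $r_{l,\epsilon}$. It commutes with $\delta_{l,\epsilon}$ up to a sign depending only on $n-l$. So we may assume $l=n$, and then Proposition \ref{rho} applies.
\end{proof}

\begin{definition}
A \emph{test scheme} of dimension $n$ is a separated flat $S$-scheme $Z$ of finite type, with Cohen--Macaulay fibers of pure dimension $n$, together with an $S$-morphism $Z\to X$. A morphism $u$ from $Z$ to an open subscheme $Y\subset(\PP^1_S)^n$ is \emph{generic} if it is quasi-finite on $Z_k$.
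\end{definition}

A generic morphism is quasi-finite and flat near $Z_k$. The points $\zeta\in Z^\an$ above $\xi\in Y^\an$ correspond to the local components $Z_\zeta$ of $Z\times_Y\Spec\O_\xi$ which are finite over $\O_\xi$. The rule $\zeta\mapsto[Z_\zeta]$ defines a morphism of sheaves $u_!\Lambda\to\F^\an$. Indeed, $Z_\zeta$ spreads out to an open and closed subscheme which is finite and flat over an \'etale neighbourhood. Since $u_!$ is exact, we get
$$u_*:H^*_c(Z^\an,\Lambda)\to H^*_c(Y^\an,\F^\an).$$
By flatness, $u_*$ followed by $r_{l,\epsilon}$ on a face is the corresponding map for the test scheme $u_l^{-1}(\epsilon)$.

For a generic tuple of units $u=(u_1,\dots,u_d)$ on a test scheme of dimension $d$ we put
$$\phi_Z(u)=\rho_d\circ u_*:H^d_c(Z^\an,\Lambda)\to\F(S).$$

\begin{lemma}\label{formal}
\begin{enumerate}
\item If $f:Z'\to Z$ is \'etale, then $\phi_{Z'}(u)=\phi_Z(u)\circ f_!$ on $H^d_c(Z'^\spl,\Lambda)$.
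\item If $f:Z'\to Z$ is a finite flat morphism of test schemes of degree $e$, then $\phi_{Z'}(u)\circ f^*=e\,\phi_Z(u)$.
\item For a monic polynomial $P$ over $\O(Z)$ let $f_P:Z_P\to Z$ be its zero scheme in $\A^1_Z$. For a fixed tuple of functions on $\A^1_Z$, the map $\phi_{Z_P}\circ f_P^*$ is additive with respect to products of polynomials, whenever it is defined.
\end{enumerate}
\end{lemma}
\begin{proof}
These identities hold for the cycles $[Z_\zeta]$. In (1) the finite \'etale map $Z'_{\zeta'}\to Z_\zeta$ has trivial residue extension, so it is an isomorphism.
\end{proof}

\section{Symbols in general position}\label{secS}
Let $Z$ be an affine test scheme of dimension $d$. Since $d$ is the top degree,
$$W\mapsto\D(W)=\mathrm{Hom}(H^d_c(W,\Lambda),\F(S))$$
is a sheaf on $Z^\an$.

Let $\Sigma\subset Z_k$ be a finite set of closed points and $R$ the semilocal ring of $Z$ at $\Sigma$. Let $\D(R)$ be the colimit of $\D(V^\an)$ over the open neighbourhoods $V$ of $\Sigma$. We call a tuple in $(R^\times)^d$ generic if it is generic on some $V$. It then defines an element $\phi(u)\in\D(R)$. For $R'=R[x]/(P)$ with $P$ monic, the pull-back $f_P^*$ induces a map $N:\D(R')\to\D(R)$.

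\begin{lemma}\label{general}
Let finitely many generic tuples be given, over $R$ or over rings $R'$ as above, together with finitely many units of these rings. There are $w_1,\dots,w_d\in R^\times$ with the following property. If any set of entries of a given tuple is replaced, the $l$-th entry by $w_l$ times a given unit, then the resulting tuple is generic. In particular generic tuples exist.
\end{lemma}
\begin{proof}
We choose $w_1,w_2,\dots$ successively. For each resulting tuple, consider the entries which are not replaced together with those replaced at indices less than $l$. By induction, the fibers of this partial tuple through the points over $\Sigma$ have the expected dimension. It suffices to make the new $l$-th entries nonconstant on the components $V$ of these fibers. There are finitely many $V$, all of positive dimension.

By prime avoidance there is $y$ in the Jacobson radical of $R$ which vanishes identically on no $V$. Then $y$ is nonconstant on $V$, so it has a pole at some discrete valuation of $k(V)/k$. The element $w_l=1+y^n$ works for $n\gg0$. The same argument, with no entries kept, produces generic tuples.
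\end{proof}

Fix an index $l$ and units $u_j\in R^\times$ for $j\neq l$. We display only the $l$-th entry of a tuple. Let $P\in R[x]$ be monic with $P(0)\in R^\times$, and suppose that the tuple with $l$-th entry $x$ is generic over $R[x]/(P)$. We then put $\phi[P]=N\phi(x)\in\D(R)$.

\begin{proposition}\label{pencil}
If $P$ and $Q$ are two such polynomials with $\deg P=\deg Q$ and $P(0)=Q(0)$, then $\phi[P]=\phi[Q]$.
\end{proposition}
\begin{proof}
For $c\in R^\times$, let $T\subset Z\times\PP^1\times\PP^1$ be the divisor $y_0\,c\,P(x)=y_1Q(x)$, homogenised in $x$. After shrinking $Z$, it is a test scheme of dimension $d+1$ which is proper over $Z$. Put $y=y_1/y_0$ and
$$v=(u_1,\dots,u_{l-1},x,y,u_{l+1},\dots,u_d):T\to(\PP^1)^{d+1}.$$

We first choose $c$ so that $v$ is generic. By the hypothesis on $P$, the fibers of $(u_j)_{j\neq l}$ through $\Sigma$ are curves. Let $V$ be one of their components over $\bar k$, passing through a point over $\Sigma$. We need that $y_0cP(x_0)-y_1Q(x_0)$ does not vanish identically on $V$, for any $x_0$ and $(y_0:y_1)$ in $\PP^1(\bar k)$.

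Neither $P(x_0)$ nor $Q(x_0)$ vanishes identically on $V$, by the genericity hypothesis. At a fixed place of $V$, the orders of these two functions are bounded independently of $x_0$, since the functions lie in a finite-dimensional $\bar k$-vector space. As in Lemma \ref{general}, we can give $c$ a pole of larger order at some place of each $V$. Then $v$ is quasi-finite at all closed points of $T_k$ above $\Sigma$. Since $T\to Z$ is proper, $v$ is generic after shrinking $Z$.

The four faces $x=0$, $x=\infty$, $y=0$, $y=\infty$ of $T$ are pairwise disjoint. The first two are copies of $Z$ on which $y=c$. The last two are $Z_P$ and $Z_Q$.

Let $\chi\in H^d_c(Z^\an,\Lambda)$. Pull it back to $T$ and apply $v_*$, taking for $Y$ the union of $\Gm^{d+1}$ and the four open faces. The restriction of the resulting class to the faces has zero boundary in $H^{d+1}_c((\Gm^{d+1})^\an,\F^\an)$. Now apply $\rho_{d+1}$ and Corollary \ref{faces}. The contributions of $x=0$ and $x=\infty$ cancel. What remains is $\pm(\phi[P]-\phi[Q])(\chi)=0$.
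\end{proof}

By Lemma \ref{formal}(3), we have $\phi[\prod(x-v_j)]=\sum\phi(v_j)$. In particular
\begin{equation}\label{affine}
\phi(v_1)+\phi(v_2)=\phi(v_3)+\phi(v_4)\qquad\text{if }v_1v_2=v_3v_4,
\end{equation}
provided that the four tuples are generic.

Now let $u\in(R^\times)^d$ be arbitrary. We call $w\in(R^\times)^d$ a \emph{multiplier} for $u$ if all $2^d$ tuples with $j$-th entry $w_j$ or $w_ju_j$ are generic. Multipliers exist by Lemma \ref{general}. Define
\begin{equation}\label{Phi}
\Phi(u)=\sum_{e\in\{0,1\}^d}(-1)^{d-\sum e_j}\,\phi(w_1u_1^{e_1},\dots,w_du_d^{e_d}).
\end{equation}

\begin{proposition}\label{symbols}
The element $\Phi(u)\in\D(R)$ does not depend on $w$. It is multilinear in $u$, and it vanishes if $u_j+u_l=1$ for some $j\neq l$.
\end{proposition}
\begin{proof}
By \eqref{affine}, the difference $\phi(w_lu_l)-\phi(w_l)$ does not depend on $w_l$, as long as all tuples involved are generic. Given two multipliers, Lemma \ref{general} provides a third one which can be reached from either by changing one entry at a time. So $\Phi(u)$ is well defined. Multilinearity follows from
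$$\phi(wvv')-\phi(w)=\bigl(\phi(wv\cdot v')-\phi(wv)\bigr)+\bigl(\phi(wv)-\phi(w)\bigr).$$

Let $u_j=a$ and $u_l=1-a$. Put $R'=R[\alpha]/(\alpha^m-a)$, so that $1-\alpha$ has norm $1-a$. Let $u'$ be the tuple over $R'$ obtained from $u$ by replacing $u_l$ with $1-\alpha$. Choose $w\in(R^\times)^d$ which is a multiplier for both $u$ and $u'$.

Let $P$ be the characteristic polynomial of $w_l(1-\alpha)$, so that $R[x]/(P)=R'$. It has the same degree and constant term as $(x-w_l(1-a))(x-w_l)^{m-1}$. Fix the entries other than the $l$-th in \eqref{Phi}. Proposition \ref{pencil} and Lemma \ref{formal} give
$$N\phi(w_l(1-\alpha))=\phi(w_l(1-a))-\phi(w_l),\qquad N\phi(w_l)=m\,\phi(w_l)=0.$$
Therefore $\Phi(u)=N\Phi(u')$. The $j$-th entry of $u'$ is $\alpha^m$, so $\Phi(u')=0$ by multilinearity over $R'$.
\end{proof}

\section{Main theorem}
In this section we prove Theorem \ref{trace} and apply it to discrete valuation rings.

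We first recall Koszul classes. Let $Z\subset X$ be connected, finite and flat over $S$. Suppose that it is defined on an affine open $U\supset Z$ by a regular sequence $f_1,\dots,f_d$. Put $U^\circ=U\setminus\{f_1\cdots f_d=0\}$. The tensor product of the $d$ extensions
$$0\to\Z_{\{f_j\neq0\}}\to\Z_U\to\Z_{\{f_j=0\}}\to0$$
sends $1\in H^0(Z,\Z)$ to a class $\chi_f\in H^d(X,\Z_{U^\circ})$. The \emph{Koszul class} of $Z$ is the image of $\chi_f$ under the map $\Z_{U^\circ}\to\K_d$ given by the symbol $\{f_1,\dots,f_d\}$.

\begin{proof}[Proof of Theorem \ref{trace}]
Let $U\to X$ be affine and \'etale, and let $u$ be a tuple of units on $U$. A multiplier at one closed point of $U_k$ is a multiplier at all closed points of a neighbourhood. So the germs \eqref{Phi} glue to a section $\Phi(u)\in\D(U^\an)$. By Proposition \ref{symbols} this section is multilinear and kills the Steinberg relations. By Lemma \ref{formal}(1), the pairings $(\chi,u)\mapsto\Phi(u)(\chi)$ satisfy the relations of Lemma \ref{coend}. Since $X^\an$ is compact, we obtain
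$$\tr:H^d(X_1,i^*\K_d/m)\to H^d(X^\an,(\K_d/m)^\an)\to\F(S).$$
The maps $u_*$ and $\rho_d$ commute with the allowed base changes of $S$, and multipliers remain multipliers. So $\tr$ commutes with these base changes.

It remains to compute the trace of a Koszul class. Take $w_j=1+f_j$. At the closed point of $Z$, the fiber of each of the $2^d$ maps $(w_jf_j^{e_j})_j$ is locally that point. After shrinking $U$, the $w_j$ are units and all these maps $U\to\A^d$ are generic. So \eqref{Phi} holds on all of $U^\circ$.

If $e_l=0$, the corresponding tuple consists of units on $U\setminus\{\prod_{j\neq l}f_j=0\}$. The class $\chi_f$ is a boundary from $f_l=0$, so it maps to zero on this open set. By Lemma \ref{formal}(1) the term does not contribute.

For the remaining tuple $(w_jf_j)_j$, the class $\chi_f$ is the iterated boundary of $1\in H^0(Z^\an,\Lambda)$ along the faces. Applying Corollary \ref{faces} $d$ times gives $\pm[Z]$, with a sign depending only on $d$. We absorb this sign into $\tr$.
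\end{proof}

We return to the situation of the introduction, with $S=\Spec A$. Assume that $A$ has characteristic $p$, or that $X$ is smooth and $m$ is a power of $p$. In the first case the sheaves $\hat{\mathcal K}^M_*$ have Gersten resolutions on $X$ and on $X\times\PP^1$ \cite{Ke09,Ke10}. In the second case the sheaves $\hat{\mathcal K}^M_*/m$ have them \cite{LM}. Put
$$G=H^d(X_1,i^*\K_d/m),\qquad G_n=H^d(X_1,\K_{d,X_n}/m).$$
Bloch's formula defines $\res:\CH^d(X)/m\to G$. The class of a regular horizontal curve is its Koszul class, up to a sign depending only on $d$, because the iterated tame symbol of a regular system of parameters is $\pm1$.

\begin{proposition}\label{split}
There is a homomorphism $\tau:G\to h_0(X/S)/m$ such that $\tau\circ\res$, followed by the natural map to $\CH^d(X)/m$, is the identity. In particular $\res:\CH^d(X)/m\to G$ is split injective.
\end{proposition}
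\begin{proof}
It is well known that $\CH^d(X)$ is generated by horizontal curves; we recall the argument. Let $\gamma\subset X_1$ be an integral curve. By prime avoidance there are $d$ hypersurfaces whose equations generate the maximal ideal of $\O_{X,\gamma}$, and whose intersection with $X_1$ consists of $\gamma$ and finitely many points. Their intersection in $X$ is $\gamma$ plus a horizontal cycle. It is rationally equivalent to a multiple of a horizontal complete intersection.

Let $X'=X\times\PP^1$. Define $\tau$ as the composite of pull-back to $X'$, multiplication by $c_1(\O(1))$, the trace of $X'$ and push-forward to $X$.

Let $Z\subset X$ be an integral horizontal curve with normalisation $\tilde Z$. Since $k$ is perfect, $\O(\tilde Z)=A[\theta]$ for some $\theta$. This embeds $\tilde Z$ as a regular curve in $X\times\A^1$. Scaling $\theta$ shows that $\tilde Z$ is rationally equivalent to $Z\times0$. So the image of $\res(Z)$ on $X'$ is the Koszul class of $\tilde Z$, up to a sign depending only on $d$. By Theorem \ref{trace}, after adjusting the sign, $\tau(\res(Z))=[Z]$.
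\end{proof}

We will use the following form of the theorem of L\"uders \cite[Prop.~5.1, Rem.~5.2, Cor.~5.4]{Lu17}:
\begin{equation}\label{lueders}
\text{if $X$ is smooth over $A$, then $\CH^d(X)/p^r\to G_n$ is surjective for all $n$.}
\end{equation}

\begin{corollary}\label{mixed}
If $K$ has characteristic zero and $X$ is smooth, then $\CH^d(X)/p^r\to G_n$ is bijective for $n\gg0$.
\end{corollary}
\begin{proof}
The kernel of $i^*\K_d\to\K_{d,X_n}$ is generated by symbols with an entry in $1+\pi^n\O$. For $n\gg0$ such entries are $p^r$-th powers in the henselian local rings along $X_1$. So $G=G_n$, and we conclude by Proposition \ref{split} and \eqref{lueders}.
\end{proof}

\section{Relation with the cycle class map}
In this section $k$ is finite, $A=k[[\pi]]$ and $m=p^r$. We prove Theorem \ref{main} and Corollary \ref{profinite}.

For an $\mathbb F_p$-scheme $Y$ consider the complex
$$\C_Y=\bigl[W_r\Omega^d_Y\xrightarrow{1-F}W_r\Omega^d_Y/dV^{r-1}\Omega^{d-1}_Y\bigr].$$
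Let $\nu_Y$ and $\tilde\nu_Y$ be its kernel and cokernel in the Nisnevich topology. If $Y$ is regular, then $\C_Y$ is the derived direct image of the \'etale sheaf $W_r\Omega^d_{Y,\log}$, and $d\log$ identifies $\hat{\mathcal K}^M_d/p^r$ with $\nu_Y$ (see \cite{CSS,Sh,Mo}).

\begin{lemma}\label{rigid}
The map $i^*\tilde\nu_X\to\tilde\nu_{X_n}$ is an isomorphism for all $n$.
\end{lemma}
\begin{proof}
Let $(R,\mathfrak m)$ be a regular henselian local $\mathbb F_p$-algebra. The maps $\tilde\nu(R)\to\tilde\nu(R/I)\to\tilde\nu(R/\mathfrak m)$ are surjective for every ideal $I\subset\mathfrak m$. So it suffices to show that their composite is injective.

For $r=1$ this is well known (cf.\ \cite{CMM}). Modulo exact forms, the kernel of $\Omega^d_R\to\Omega^d_{R/\mathfrak m}$ is generated by forms $y\,d\log b_1\cdots d\log b_d$ with $y\in\mathfrak m$. These lie in the image of $1-F$, because $y=x-x^p$ for some $x\in\mathfrak m$.

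For general $r$, use the exact sequence
$$0\to\Omega^d_{\log}\to W_r\Omega^d_{\log}\to W_{r-1}\Omega^d_{\log}\to0$$
over $R$ and over $R/\mathfrak m$. It is exact on global sections, since these are generated by symbols. Hence it induces short exact sequences on $H^1_{\et}=\tilde\nu$, and the claim follows by induction.
\end{proof}

\begin{proposition}\label{continuity}
The group $H^d_{\et}(X,W_r\Omega^d_{X,\log})$ is profinite, and the map $G\to\varprojlim_nG_n$ is injective. If $X$ is smooth, then the right vertical map in \eqref{square} is bijective.
\end{proposition}
\begin{proof}
The scheme $X$ is $F$-finite. So the terms of $\C_X$ are coherent sheaves on the proper $W_{r+1}(A)$-scheme $W_{r+1}(X)$ \cite{LZ}. The terms of $\C_{X_n}$ are their quotients by a filtration equivalent to the $[\pi]$-adic one (see \cite[Sec.~2]{Mo}). Proper base change and the theorem on formal functions give
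$$R\Gamma(X_1,i^*\C_X)\cong R\Gamma_{\et}(X,W_r\Omega^d_{X,\log})\cong R\varprojlim_nR\Gamma(X_1,\C_{X_n}).$$
The groups $H^q(X_1,\C_{X_n})$ are finite. This proves the first assertion.

Consider the triangles $\nu_{X_n}\to\C_{X_n}\to\tilde\nu_{X_n}[-1]$. By Lemma \ref{rigid} their third term does not depend on $n$, and it agrees with the third term of the corresponding triangle for $i^*\C_X$. Hence
$$R\Gamma(X_1,i^*\nu_X)\cong R\varprojlim_n R\Gamma(X_1,\nu_{X_n}).$$
The system $H^{d-1}(X_1,\nu_{X_n})$ is an extension of a system of finite groups by a system of quotients of a fixed group. So its $\varprojlim^1$ vanishes, and $G\cong\varprojlim_nH^d(X_1,\nu_{X_n})$. This isomorphism factors through $\varprojlim_nG_n$ via $d\log$, which proves the second assertion.

Let $X$ be smooth. By Lemma \ref{rigid}, the two maps
$$R\Gamma(X_1,i^*\nu_X)\to R\Gamma(X_1,i^*\C_X),\qquad R\Gamma(X_1,\nu_{X_1})\to R\Gamma(X_1,\C_{X_1})$$
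have the same cone. The second map is bijective on $H^{d-1}$ and $H^d$. This follows from the low degree cases of Kato's conjecture \cite[Thm.~0.3]{JS}; see the proof of \cite[Lem.~6.7]{Lu17}. Moreover $H^{d+1}(X_1,\nu_{X_1})=0$. So the cone is acyclic in degrees $d-1$ and $d$, and the first map is bijective on $H^d$.
\end{proof}

By Proposition \ref{split}, $e=\res\circ\tau$ is a projector of $G$ onto the image of $\CH^d(X)/p^r$. The next lemma says that it is continuous. This is where we need Theorem \ref{trace} over a base of dimension two.

\begin{lemma}\label{projector}
The projector $e$ preserves the kernel of $G\to G_n$.
\end{lemma}
\begin{proof}
Let $S'$ be the spectrum of the henselisation of $A[c]$ at $(\pi,c)$. Let $s_0,s_n:S\to S'$ be the sections $c=0$ and $c=\pi^n$. The scheme $X_{S'}$ is regular and has closed fiber $X_1$. Let $G'$ be the analogue of $G$ for $X_{S'}$.

The kernel of $i^*\K_d/m\to\K_{d,X_n}/m$ is generated by symbols with an entry $1+\pi^nx$. Such a symbol is the image under $s_n^*-s_0^*$ of the symbol with entry $1+cx$. Since $H^d(X_1,-)$ is right exact, we get an exact sequence
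$$G'\xrightarrow{s_n^*-s_0^*}G\to G_n\to0.$$

Let $\Gamma\in G'$. The definition of $\tau$ makes sense over $S'$ and commutes with $s_0^*$ and $s_n^*$. Choose a cycle $z\in c(X_{S'}/S')$ which represents $\tau(\Gamma)$. By Bloch's formula on $X_{S'}$ it has a class $\Gamma'\in G'$. Bloch's formula is compatible with restriction to the divisors $c=0$ and $c=\pi^n$. Therefore
$$e\bigl((s_n^*-s_0^*)\Gamma\bigr)=\res(s_n^*z-s_0^*z)=(s_n^*-s_0^*)\Gamma',$$
and this element vanishes in $G_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from Propositions \ref{split} and \ref{continuity}.

For (2), it remains to show that $e$ is the identity. Let $\gamma\in G$ and $n\geq1$. By \eqref{lueders} we can write $\gamma=\res(z)+\gamma_n$ with $\gamma_n\in\ker(G\to G_n)$. Then $e\gamma-\gamma=e\gamma_n-\gamma_n$, which vanishes in $G_n$ by Lemma \ref{projector}. As $n$ is arbitrary, Proposition \ref{continuity} gives $e\gamma=\gamma$.
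\end{proof}

\begin{proof}[Proof of Corollary \ref{profinite}]
The group $\CH_0(X_K)/p^r$ is the cokernel of the map $\CH_1(X_1)\to\CH^d(X)/p^r$. Let $j:X_K\to X$ be the inclusion. By the Gersten resolutions, this map is, up to sign, the boundary map of the sequence of Nisnevich sheaves
$$0\to\hat{\mathcal K}^M_{d,X}/p^r\to j_*\hat{\mathcal K}^M_{d,X_K}/p^r\to i_*\hat{\mathcal K}^M_{d-1,X_1}/p^r\to0.$$
Passing to the associated \'etale sheaves, we see that its composite with $\varrho$ factors through $H^{d-1}_{\et}(X_1,W_r\Omega^{d-1}_{X_1,\log})$. This group is finite. Now apply Theorem \ref{main}(2) and Proposition \ref{continuity}.
\end{proof}

\begin{remark}
Smoothness enters Theorem \ref{main}(2) in two places: in \eqref{lueders}, and in the comparison of Nisnevich and \'etale cohomology on $X_1$. For regular models which are not smooth we have proved injectivity only. We have also not treated the groups $\CH^{d+j}(X,j)$ with $j>0$, which are considered in \cite{Lu17,Lu26}.
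\end{remark}

\end{document}
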